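\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\RHom}{\operatorname{RHom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Perf}{\operatorname{Perf}\nolimits}
\newcommand{\HH}{\operatorname{HH}\nolimits}
\newcommand{\HC}{\operatorname{HC}\nolimits}
\newcommand{\dt}{\operatorname{dt}\nolimits}
\newcommand{\LS}{\operatorname{\underline{Sdim}}\nolimits}
\newcommand{\US}{\operatorname{\overline{Sdim}}\nolimits}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\Kr}{\widetilde{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
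\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{The Rouquier dimension of smooth and proper dg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{18G80, 16E45, 16E40, 19D55, 14F08}

\keywords{Rouquier dimension, Serre dimension, ghost maps}

\begin{abstract}
We prove that in characteristic zero the Rouquier dimension of a
smooth and proper dg algebra is at most its upper Serre dimension,
as conjectured by Elagin and Lunts, and at least its lower Serre
dimension minus one.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Rouquier}, Rouquier attached to every triangulated category
a dimension, which counts the cones needed to build all objects from
a single one. For the derived category of a finite dimensional
algebra it is at most the global dimension, and for that of a smooth
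projective variety $X$ it lies between $\dim X$ and $2 \dim X$.

Exact values have been hard to obtain. Lower bounds come from ghost
maps. Oppermann \cite{Oppermann1, Oppermann2} and Bergh and
Oppermann \cite{BO} produced such maps by differentiating a family
of modules at a parameter where finitely many matrices have maximal
rank, but this requires that a suitable family be known. Upper
bounds have come from explicit resolutions, as for curves (cf.\
\cite{Orlov}) and toric varieties (cf.\ \cite{FH, HHL}). A general
upper bound was proposed by Elagin and Lunts in \cite{EL}. They
defined the lower and upper Serre dimensions of a smooth and proper
dg algebra, and conjectured that when these agree, the Rouquier
dimension does not exceed their common value. This is the first
inequality of \cite[Conjecture 1.1]{EL}.

In this paper, we prove this inequality in characteristic zero,
without assuming that the two Serre dimensions agree. We also show
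that the Rouquier dimension is at least the lower Serre dimension
minus one. For instance, a smooth and proper fractional Calabi--Yau
category of non-integral dimension $s$ has Rouquier dimension
exactly $\lfloor s \rfloor$. Both bounds rest on the idea in
\cite{BO} that ghost maps are derivatives with respect to a generic
parameter. For the lower bound, algebraic $K$-theory supplies a
family to which the maximal rank argument applies. For the upper
bound, we reverse the idea: in the limit, arbitrary chains of ghost
maps are derivatives with respect to a parameter ring which is von
Neumann regular, and the $K$-theory of such rings limits their
length.

\section{Rouquier dimension and Serre dimension}

We fix a field $k$ of characteristic zero and a dg $k$-algebra $A$
which is not acyclic. We assume that $A$ is \emph{proper}, that is,
its total cohomology is finite dimensional, and \emph{smooth}, that
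is, $A$ is perfect over $A^e = A^{\mathrm{op}} \otimes_k A$.
Gradings are cohomological, modules are right dg modules unless we
say otherwise, and tensor products over dg algebras are derived. For
a complex $X$, we write $\sup X$ and $\inf X$ for the supremum and
infimum of $\{ i \mid H^i(X) \neq 0 \}$. The derived category is
denoted $\D(A)$, and its subcategory of perfect modules $\Perf A$.

For $G \in \Perf A$, put $\langle G \rangle_0 = 0$, and let $\langle
G \rangle_{n+1}$ consist of the direct summands of extensions of an
object of $\langle G \rangle_n$ and a finite sum of shifts of $G$.
The \emph{Rouquier dimension} is
$$\dim ( \Perf A ) \stackrel{\text{def}}{=} \inf \{ d \mid \Perf A =
\langle G \rangle_{d+1} \text{ for some } G \in \Perf A \}.$$ It is
the same for left and right modules, because of the duality
$\RHom_A(-,A)$. A morphism $g$ is a \emph{$G$-ghost} if $\Hom (G[i],
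g)=0$ for all $i$. The following is well known; a composition of
zero morphisms means an identity.

\begin{lemma}\label{ghost}
Let $m \ge 0$. Then $\Perf A = \langle G \rangle_m$ if and only if
every composition of $m$ $G$-ghosts in $\Perf A$ is zero.
\end{lemma}

\begin{proof}
Necessity is \cite[Lemma 4.11]{Rouquier}. Conversely, given $F_0 \in
\Perf A$, let $F_{i+1}$ be the cone of the evaluation map
$\Hom^*(G,F_i) \otimes_k G \to F_i$. Each $F_i \to F_{i+1}$ is a
$G$-ghost in $\Perf A$, and the fibre of $F_0 \to F_m$ lies in
$\langle G \rangle_m$. If this map is zero, then $F_0$ is a summand
of its fibre.
\end{proof}

Consider the bimodules $A^* = \Hom_k(A,k)$ and $A^! =
\RHom_{A^e}(A,A^e)$, both replaced by cofibrant resolutions. Then $S
= - \otimes_A A^*$ is a Serre functor on $\Perf A$, with inverse $-
\otimes_A A^!$ (cf.\ \cite{Shklyarov}). The \emph{lower} and
\emph{upper Serre dimensions} of \cite[Definition 5.3]{EL} are
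$$\LS A \stackrel{\text{def}}{=} \liminf_{r \to \infty} \frac{- \sup
S^rA}{r}, \qquad \US A \stackrel{\text{def}}{=} \limsup_{r \to
\infty} \frac{- \inf S^rA}{r}.$$ We call a cofibrant bimodule $M$
\emph{contracting} if $- \otimes_A M$ is an autoequivalence of
$\Perf A$ and $\sup M^{\otimes_A r}$ tends to $- \infty$ as $r$
grows. The Serre dimensions enter our proofs only through the next
lemma.

\begin{lemma}\label{contracting}
Let $m$ be an integer. If $m < \LS A$, then $A^*[-m]$ is
contracting. If $m > \US A$, then $A^![m]$ is contracting.
\end{lemma}

\begin{proof}
The first claim is immediate from the definition. So is the second,
once we note that Serre duality gives $\sup S^{-r}A = - \inf
S^{r+1}A$.
\end{proof}

We also need two uniform estimates which follow from smoothness.

\begin{lemma}\label{estimates}
There is an integer $c \ge 0$ such that the following hold for all
$X,Y \in \D(A)$.
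\begin{enumerate}
\item[(i)] If $\Hom (X,Y[i]) \neq 0$, then there are integers $a,b$
with $H^a(X) \neq 0$, $H^b(Y) \neq 0$ and $|b-a-i| \le c$.
\item[(ii)] If $X$ is perfect, then every morphism $X \to Y$ factors
through a perfect module $X'$ with $\sup X' \le \sup Y + c$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\D(A^e)$, the bimodule $A$ is a summand of a bimodule $P$ having
a finite filtration with quotients $A^e[j]$, say with $|j| \le c_0$.
Since $\RHom_A(X,Y) = \RHom_{A^e}(A, \Hom_k(X,Y))$, part (i) holds
for any $c \ge c_0$. Moreover, $Y$ is a summand of $Y \otimes_A P$,
which is a finite extension of modules $H^*(Y) \otimes_k A[j]$.
Hence $Y$ is a summand of a semifree module with generators in
degrees at most $\sup Y + c_0$. A morphism from $X$ to this module
factors through a semifree submodule spanned by finitely many of the
generators. Thus (ii) holds for any $c \ge c_0 + \sup A$.
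\end{proof}

\section{Tensor algebras}

By a \emph{pair} $(B,N)$ we mean a dg $\Q$-algebra $B$ and a
bimodule $N$ which is homotopically flat on each side. The tensor
algebra $T_B(N) = \bigoplus_{r \ge 0} N^{\otimes_B r}$ is graded by
the \emph{weight} $r$. We write $K$ for nonconnective $K$-theory,
and $\HH$ and $\HC^-$ for Hochschild and negative cyclic homology
\emph{over $\Q$}. These are localizing invariants: they are Morita
invariant, and take dg quotients to fibre sequences. The Dennis
trace $\dt \colon K_j \to \HH_j$ is natural and factors through
$\HC^-_j$ (cf.\ \cite{BGT, LT1}). For an algebra augmented over $B$,
such as $T_B(N)$ or the trivial extension $B \ltimes N[-1]$, we
denote by $\Kr_j$ the cokernel of the split inclusion of $K_j(B)$.

The weight one part of the cyclic bar construction of $T_B(N)$ is
the free cyclic object on the simplicial object computing
$\HH_*(B,N)$. Its homology is therefore $\HH_*(B,N) \otimes
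H_*(S^1)$, and the Connes operator gives an injective map
$$\beta \colon \HH_{j-1}(B,N) \to \HH_j(T_B(N)).$$
This map is natural in the pair and has its image in weight one. By
contrast, the Dennis trace of a class coming from $K_j(B)$ has
weight zero.

The first part of the following lemma goes back to Waldhausen
\cite{Waldhausen}, and was extended to ring spectra by Land and
Tamme \cite{LT2}. We give a proof since we need the second part.

\begin{lemma}\label{koszul}
Let $(B,N)$ be a pair.
\begin{enumerate}
\item[(i)] There are natural isomorphisms $\Kr_j(T_B(N)) \simeq
\Kr_{j-1}(B \ltimes N[-1])$.
\item[(ii)] For every $y \in \Kr_1(T_B(N))$ there are $F \in \Perf B$
and $\theta \colon F \to F \otimes_B N$ with the following property.
If $(B,N) \to (B',N')$ is a map of pairs for which the induced
morphism $\theta' \colon F \otimes_B B' \to F \otimes_B N'$ is zero
in $\D(B')$, then $y$ maps to zero in $\Kr_1(T_{B'}(N'))$.
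\end{enumerate}
\end{lemma}

\begin{proof}
Write $T = T_B(N)$. Let $\cQ$ be the dg category with objects $0$
and $1$, both with endomorphism algebra $B$, and with $\cQ(0,1) = B
\oplus N$ and $\cQ(1,0)=0$. Let $P_0,P_1$ be the representable
modules, and $C$ the cone of $s = (1,0) \colon P_0 \to P_1$. The
endomorphism algebra of $C$ is $(B \times B) \oplus (B \oplus
N)[-1]$, with a differential taking $(b_0,b_1)$ to $\pm (b_1-b_0)s$
in addition to the internal one. It contains $B \ltimes N[-1]$ as a
quasi-isomorphic subalgebra.

The dg functor $\cQ \to T$ with $s \mapsto 1$ turns $T$ into a
$\cQ$-module, which is right orthogonal to all shifts of $C$. Filter
it by the submodules whose values at $1$ and $0$ are the parts of
$T$ of weight $<r$ and $\le r$, respectively. The term for $r=0$ is
$P_0$, and the successive quotients are $N^{\otimes_B r} \otimes_B
C$. Hence this module is the localization of $P_0$ away from $C$. By
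the localization theorem of \cite{Neeman}, the sequence
$$\operatorname{thick} C \to \Perf \cQ \to \Perf T$$
is exact up to summands. It gives a fibre sequence
$$K(B \ltimes N[-1]) \to K(B) \oplus K(B) \to K(T),$$
and splitting off the same sequence for $N=0$ proves (i).

Every perfect $\cQ$-module is the cone of a morphism $F_0 \otimes_B
P_0 \to F_1 \otimes_B P_1$ with $F_0,F_1 \in \Perf B$. Such a
morphism has two components, $F_0 \to F_1$ and $F_0 \to F_1
\otimes_B N$. The first is invertible precisely when the cone is
killed by extension of scalars along $\cQ \to T \to B$, and this
holds on $\operatorname{thick} C$. Thus the class corresponding to
$y$ is represented by the cone of a morphism $(1_F, \theta )$. Its
image over $(B',N')$ is represented by the cone of $(1, \theta')$,
which comes from $K_0(B')$ when $\theta'=0$.
\end{proof}

Our aim is to lift the image of $\beta$ to $K$-theory. Denote by
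$\Kinf$ the fibre of the trace $K \otimes \Q \to \HC^-$; it is again
a localizing invariant. For algebras without cohomology in positive
degrees we have Goodwillie's theorem, which we use in the form given
in \cite[Section 3]{LT1}.

\begin{proposition}\cite{Goodwillie}\label{goodwillie}
Let $B \to B'$ be a map of dg $\Q$-algebras with cohomology in
degrees $\le 0$. If $H^0(B) \to H^0(B')$ is surjective with
nilpotent kernel, then $\Kinf (B) \to \Kinf (B')$ is an equivalence.
\end{proposition}

Our tensor algebras may have cohomology in positive degrees, and we
remove it one degree at a time. The strategy of resolving a category
in finitely many steps by connective ones is that of Levy and
Sosnilo \cite{LevySosnilo}; we prove the version we need.

Let $\cC$ be a small pretriangulated dg category over $k$, and $M
\colon \cC \to \cC$ a dg functor which is a quasi-equivalence. Let
$T \cC$ be the dg category with the same objects as $\cC$ and with
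morphism complexes $\bigoplus_{r \ge 0} \cC (X,M^rY)$, where $f
\colon X \to M^rY$ and $g \colon Y \to M^{r'}Z$ compose to
$M^r(g)f$. For a class $\cV$ of objects of $\cC$, closed under
homotopy equivalence, put
$$\cR = \{ Y \in \D ( \cC ) \mid \Hom (V,Y[i]) = 0 \text{ for all } V
\in \cV \text{ and } i>0 \}.$$ We say that $\cV$ has \emph{width
$w$} if the following hold:
\begin{enumerate}
\item[(a)] $\cV [-1] \subseteq \cV$ and $M^{-1} \cV \subseteq \cV$, and
there are $\ell, s \ge 1$ with $M^{- \ell} \cV \subseteq \cV [-1]$
and $M \cV \subseteq \cV [s]$,
\item[(b)] every object of $\cC$ lies in a shift of $\cV$ and in a
shift of $\cR$,
\item[(c)] every morphism $X \to Y[w]$ with $X \in \cC$ and $Y \in \cR$
factors through an object of $\cC \cap \cR$.
\end{enumerate}

\begin{lemma}\label{width}
Suppose $\cC$ has a class $\cV$ of width $w \ge 1$, and let
$\Lambda$ be an ordinary $\Q$-algebra. Then the invariant $\Kinf (-
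\otimes_{\Q} \Lambda )$ takes $\cC \to T \cC$ to an equivalence.
\end{lemma}

\begin{proof}
We first enlarge $\cC$. Put
$$\cL = \{ Z \in \D ( \cC ) \mid \Hom (Z,Y[i]) = 0 \text{ for all } Y
\in \cR \text{ and } i>0 \}.$$ Then $\cV \subseteq \cL$, and both
$\cL$ and $\cR$ are closed under extensions and direct sums. Every
module $X$ fits into a triangle
\begin{equation}\label{decomposition}
Z \to X \to Y[1] \to Z[1], \qquad Z \in \cL, \quad Y \in \cR.
\end{equation}
This is the usual construction of a weight structure (cf.\
\cite{Bondarko, Pauksztello}). Namely, cone off all morphisms from
objects of $\cV$ to $X$, repeat this countably many times, and call
the union $Y[1]$. Then $Y \in \cR$ by compactness. The fibre $Z$ has
an exhaustive filtration whose quotients are sums of objects of
$\cV$. Applying $\Hom (-,Y')$ with $Y' \in \cR$ to the filtration
gives a tower of surjections, and so the Milnor sequence shows that
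$Z \in \cL$.

Fix an infinite cardinal $\kappa$ bounding the number of morphisms
in $\cC$. Let $\cW$ be the dg category of semifree $\cC$-modules
with at most $\kappa$ generators which lie in a shift of $\cL$ and
in a shift of $\cR$; we work with a small model closed under the
operations below. It is pretriangulated, and contains $\cC$ by (b).
For $X \in \cW$, the triangle \eqref{decomposition} just constructed
lies in $\cW$. Extend $M$ to modules by extension of scalars. From
(a) we get
$$M \cR \subseteq \cR, \qquad M^{\ell} \cR \subseteq \cR [1], \qquad
M^{-1} \cR \subseteq \cR [-s].$$ Therefore $\cL$ satisfies the
inclusions in (a), and $M$ restricts to a quasi-equivalence of
$\cW$. It induces a quasi-equivalence of the Drinfeld quotient $\cC'
= \cW / \cC$.

We claim that $T \cC'$ is a dg quotient of $T \cW$ by $T \cC$. By
\cite[Proposition 1.4]{Drinfeld}, an essentially surjective dg
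functor which kills a subcategory is a dg quotient if and only if,
for every object $X$, the cone of the map it induces on $\Hom (X,-)$
is a module induced from the subcategory. Hence the cone $U$ of $\cW
(X,-) \to \cC' (X,-)$ is induced from $\cC$. The corresponding cone
for $T \cW \to T \cC'$ is $\bigoplus_r U(M^r-)$. This is the module
induced from $U$ along $\cW \to T \cW$, and so it is induced from $T
\cC$, proving the claim. Now the functor $X \mapsto
X^{(\mathbb{N})}$ on $\cW$ commutes with $M$, so by the Eilenberg
swindle our invariant vanishes on $\cW$ and on $T \cW$. It is
therefore enough to prove the assertion for $\cC' \to T \cC'$.

Next we show that
\begin{equation}\label{vanishing}
\Hom_{\cC'}(Z,Y[i]) = 0 \quad \text{for } Z \in \cL \cap \cW, \ Y \in
\cR \cap \cW \text{ and } i \ge w.
\end{equation}
Such a morphism is a fraction whose numerator maps $Z$ to the cone
of some $X \to Y[i]$ with $X \in \cC$. By (c), we may refine the
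fraction so that $X \in \cR [i-w]$. The cone then lies in $\cR [1]$,
and the numerator is zero.

Suppose $w \ge 2$. Let $\cV'$ be the essential image of $\cL \cap
\cW$ in $\cC'$, and $\cR' \subseteq \D ( \cC' )$ the class it
defines. We have seen that $\cV'$ satisfies (a). By
\eqref{vanishing} we have $Y[w-1] \in \cR'$ for all $Y \in \cR \cap
\cW$, and this gives (b). Finally, by \eqref{decomposition} each $X
\in \cW$ lies in a triangle $Z[w-2] \to X \to Y[w-1] \to Z[w-1]$
with $Z \in \cL \cap \cW$ and $Y \in \cR \cap \cW$. A morphism from
$X$ to an object of $\cR'[w-1]$ vanishes on $Z[w-2]$, and so factors
through $Y[w-1]$. Thus $\cV'$ has width $w-1$, and by induction we
are reduced to the case $w=1$.

Let then $w=1$, and put $\mathcal{I} = \cL \cap \cR \cap \cW$. This
class generates $\cW$. Indeed, if $X \in \cR \cap \cL [a]$ with $a
\ge 1$, then in \eqref{decomposition} we have $Z \in \mathcal{I}$
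and $Y \in \cR \cap \cL [a-1]$, so we may induct on $a$. In fact one
object suffices. Let $Z_0$ be the sum of $\kappa$ copies of each
object of $\cV$. Applying \eqref{decomposition} to $Z_0[1]$ gives a
morphism $Z_0 \to I$ with $I \in \mathcal{I}$ and with cone in
$\cL$. Given $J \in \mathcal{I}$, choose $Z_0 \to J$ surjective on
$\Hom (V,-)$ for all $V \in \cV$. It extends to a morphism $I \to
J$, whose fibre lies in $\cR$, and which therefore splits.

Consequently $T \cC'$ is Morita equivalent to the dg algebra
$\bigoplus_{r \ge 0} \cC'(I,M^rI)$, and $\cC'$ to its weight zero
part. By \eqref{vanishing}, this algebra has no cohomology in
positive degrees, and its $H^0$ vanishes in weights $r \ge \ell$.
The same holds after tensoring with $\Lambda$, and Proposition
\ref{goodwillie} applies to the projection onto weight zero.
\end{proof}

The following consequence is the common ingredient of our two
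bounds.

\begin{theorem}\label{lifting}
Let $M$ be a contracting $A$-bimodule and $\Lambda$ an ordinary
$\Q$-algebra. For every integer $j$ and every $z \in \HH_{j-1}(A
\otimes_{\Q} \Lambda, M \otimes_{\Q} \Lambda )$, there is a class $y
\in K_j(T_A(M) \otimes_{\Q} \Lambda ) \otimes \Q$ with $\dt (y) =
\beta (z)$.
\end{theorem}

\begin{proof}
Let $\cC$ be the dg category of cofibrant perfect $A$-modules, and
write $M$ also for the functor $- \otimes_A M$. Then $T \cC$ is
Morita equivalent to $T_A(M)$. Put $\cV_0 = \{ X \in \cC \mid \inf X
\ge 0 \}$ and $\cV = \bigcup_{r \ge 0} M^{-r} \cV_0$. Since
$H^i(M^{-r}X) = \Hom (M^rA,X[i])$, Lemma \ref{estimates}(i) gives
$$\inf M^{-r}X \ge \inf X - \sup M^rA - c \qquad \text{for all } r \in
\mathbb{Z}.$$ As $M$ is contracting, this proves (a), and shows that
there is an integer $b$ with $\inf V \ge -b$ for all $V \in \cV$. By
the same lemma, every module $Y$ with $\sup Y \le -b-c$ lies in
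$\cR$, and (b) follows. Choose $a$ with $A[-a] \in \cV_0$. Then
$\sup Y \le a$ for all $Y \in \cR$, so Lemma \ref{estimates}(ii)
gives (c) for any $w \ge a+b+2c$.

By Lemma \ref{width}, the trace $K_j \otimes \Q \to \HC^-_j$ for
$T_A(M) \otimes_{\Q} \Lambda$ restricts to an isomorphism between
the kernels of the maps induced by the projection onto weight zero.
The Connes operator factors naturally through $\HC^-_j$, and so
$\beta (z)$ is the image of an element of the second kernel.
\end{proof}

\section{Generic ghost maps}

In this section we prove the lower bound. Fix $m \ge 1$, and put
$\Lambda = \Q [t_1, \dots, t_m]$. For $\alpha \in \Q^m$, let $L_i$
be the Koszul complex on $t_i - \alpha_i$ over $\Q [t_i]$, placed in
degrees $-1$ and $0$. The identity map between its two terms defines
$\Q [t_i]$-linear endomorphisms $e_i$ and $h_i$ of degrees $1$ and
$-1$, with
$$d(e_i) = 0, \qquad d(h_i) = t_i - \alpha_i, \qquad e_ih_i + h_ie_i =
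1.$$ Let $E_{\alpha}$ be the tensor product over $\Q$ of the dg
algebras $\End_{\Q}(L_i)$. It contains $\Lambda$, and the unit $\Q
\to E_{\alpha}$ is a quasi-isomorphism. Multiplication by $e = e_1
\cdots e_m$ defines a map of pairs
$$( \Lambda, \Lambda ) \to (E_{\alpha}, E_{\alpha}[m]).$$

\begin{lemma}\label{volume}
This map sends the volume form $\omega \in \HH_m( \Lambda )$, the
exterior product of the differentials of $t_1, \dots, t_m$, to $\pm
1 \in \HH_0(E_{\alpha}) = \Q$.
\end{lemma}

\begin{proof}
By the K\"unneth formula we may assume $m=1$. The class $\omega$ is
represented by $1 \otimes (t_1 - \alpha_1)$, whose image is $e_1
\otimes (t_1 - \alpha_1)$. The boundary of $e_1 \otimes h_1$ is $\pm
e_1 \otimes (t_1 - \alpha_1) \pm 1$.
\end{proof}

A perfect module $F$ over $A \otimes_{\Q} \Lambda$ is a family of
perfect $A$-modules $F_{\alpha} = F \otimes_{\Lambda} E_{\alpha}$.
Left multiplication by $e_i$ on $E_{\alpha}$ induces a morphism
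$F_{\alpha} \to F_{\alpha}[1]$, the derivative of the family with
respect to $t_i$. The next lemma is the maximal rank argument of
\cite[Lemmas 4.2 and 4.3]{BO} in this setting; see also
\cite{Oppermann1, Oppermann2}.

\begin{lemma}\label{generic}
For every such $F$ and every $G \in \Perf A$, there is an $\alpha
\in \Q^m$ for which all the morphisms $e_i \colon F_{\alpha} \to
F_{\alpha}[1]$ are $G$-ghosts.
\end{lemma}

\begin{proof}
Since $A$ is proper, $\RHom_A(G,F)$ is represented by a bounded
complex $C$ of finitely generated projective $k[t_1, \dots,
t_m]$-modules. The points at which all its differentials have
maximal rank form a non-empty open subset of $k^m$, and this subset
contains a rational point $\alpha$. Over the local ring at $\alpha$,
the complex $C$ is the sum of a contractible complex and shifts of
free modules. Localizing at $\alpha$ does not change
$$\Hom^*(G,F_{\alpha}) = H^*(C \otimes_{\Lambda} E_{\alpha}).$$
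This space is therefore a sum of shifts of $H^*(k \otimes_{\Q}
E_{\alpha}) = k$, and $e_i$ acts on each summand separately. Having
degree one, it acts as zero.
\end{proof}

What remains is to find a family whose $m$ derivatives have nonzero
composition. Theorem \ref{lifting} provides one.

\begin{proposition}\label{lower}
If $m < \LS A$, then $\dim ( \Perf A ) \ge m$.
\end{proposition}

\begin{proof}
The bimodule $M = A^*[-m]$ is contracting. Choose a degree zero
cocycle in $A^*$ taking the value $1$ at $1 \in A$. Its class $z_0
\in \HH_0(A,A^*) = \HH_{-m}(A,M)$ is nonzero, since evaluation at
$1$ is a trace on $A^*$. Put
$$(B,N) = (A \otimes_{\Q} \Lambda, M \otimes_{\Q} \Lambda ), \qquad z =
z_0 \times \omega \in \HH_0(B,N).$$ After replacing $z_0$ by a
positive integer multiple, Theorem \ref{lifting} gives $y \in
K_1(T_B(N))$ with $\dt (y) = \beta (z)$. Let $F$ and $\theta$ be
attached to $y$ by Lemma \ref{koszul}(ii).

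For $\alpha \in \Q^m$, multiplication by $e$ gives a map of pairs
$$(B,N) \to (B',N') = (A \otimes_{\Q} E_{\alpha}, M \otimes_{\Q}
E_{\alpha}[m]),$$ and the target is quasi-isomorphic to $(A,A^*)$.
By Lemma \ref{volume}, the image of $y$ has Dennis trace $\pm \beta
(z_0)$, which is nonzero of weight one. Hence this image does not
come from $K_1(B')$, and so $\theta' \neq 0$. Up to sign, $\theta'$
is the composition
$$F_{\alpha} \xrightarrow{e} F_{\alpha}[m] \xrightarrow{\theta \otimes 1}
(F \otimes_A M)_{\alpha}[m].$$ Thus $e_1 \cdots e_m \colon
F_{\alpha} \to F_{\alpha}[m]$ is nonzero for every $\alpha \in
\Q^m$. By Lemmas \ref{generic} and \ref{ghost}, there is no $G$ with
$\Perf A = \langle G \rangle_m$.
\end{proof}

\section{Von Neumann regular parameters}

In Lemma \ref{generic}, the choice of a generic point served to make
the kernels and images of finitely many matrices direct summands.
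Over a von Neumann regular ring this holds for all matrices. To
prove the upper bound, we assemble chains of ghost maps into one
family over such a ring, and show that this family kills a class
provided by Theorem \ref{lifting}.

We begin with a Hochschild class which detects all nonzero
morphisms. Let $F$ be a nonzero perfect left $A$-module. A morphism
$\varphi \colon A^! \otimes_A F \to F$ amounts to a map of pairs
$(A,A^!) \to ( \End_k F, \End_k F)$, and so by Morita invariance it
induces
$$\varphi_* \colon \HH_*(A,A^!) \to \HH_*( \End_k F) \simeq \HH_*(k).$$

\begin{lemma}\label{trace}
There are $d \ge 0$ and $z \in \HH_d(A,A^!)$ with the following
property. For every nonzero morphism $g \colon F' \to F$ of perfect
left $A$-modules, there is a morphism $\psi \colon A^! \otimes_A F
\to F'$ with $(g \psi )_*(z) \neq 0$.
\end{lemma}

\begin{proof}
We indicate by a superscript Hochschild homology relative to a field
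other than $\Q$. By smoothness, there is a class $\gamma \in
\HH_0^k(A,A^!)$ such that evaluation at $\gamma$ is an isomorphism
$\Hom_{\D(A^e)}(A^!,X) \to \HH_0^k(A,X)$ for every bimodule $X$.
Taking $X = \Hom_k(F,F')$ gives
$$\Hom (A^! \otimes_A F,F') \simeq H^0(F^* \otimes_A F') \simeq \Hom
(F',F)^*.$$ The resulting perfect pairing sends $( \psi,g)$ to the
image of $\gamma$ under $g \psi$ in $\HH_0^k( \End_k F) = k$. Thus
for $g \neq 0$ we can choose $\psi$ so that this image is $1$.

It remains to pass from $k$ to $\Q$. By \cite{Toen}, we may assume
that $A = A_0 \otimes_{k_0} k$, where $A_0$ is smooth and proper
over a finitely generated subfield $k_0$. Then $\gamma$ is the image
of the corresponding class $\gamma_0$ for $A_0$. Let $d$ be the
transcendence degree of $k_0$. The top homology of $\HH (k_0)$ is
the line $\Omega^d_{k_0/\Q}$, so a generator $\omega_0$ defines a
map $k_0[d] \to \HH (k_0)$ of $\HH (k_0)$-modules. Since
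$\HH^{k_0}(-) = \HH (-) \otimes_{\HH (k_0)} k_0$, we obtain a map
$$\iota \colon \HH_0^{k_0}(-) \to \HH_d(-),$$
natural in $k_0$-linear pairs and compatible with Morita
equivalences. Let $z$ be the image of $\iota ( \gamma_0 )$ in
$\HH_d(A,A^!)$. For $\psi$ as above, $g \psi$ sends $\gamma_0$ to $1
\in \HH_0^{k_0}(k) = k$. Hence $(g \psi )_*(z) = \iota (1)$ is the
image of $\omega_0$ in $\HH_d(k) = \Omega^d_{k/\Q}$, which is
nonzero because $k/k_0$ is separable.
\end{proof}

Next we need a vanishing result in $K$-theory. It relies on the
following two facts. The first is \cite[Lemma 2.4]{LT1}, and the
second is a special case of the d\'evissage theorem of Burklund and
Levy \cite[Theorem 1.1]{BL}.

\begin{proposition}\label{quoted}
Let $B$ be a dg algebra.
\begin{enumerate}
\item[(i)] If $n \ge 1$ and $H^i(B) = 0$ for $i>0$ and for $-n<i<0$,
then $K_j(B) \to K_j(H^0(B))$ is an isomorphism for $j \le n$.
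\item[(ii)] If $H^i(B) = 0$ for $i<0$ and $H^0(B)$ is von Neumann
regular, then $K_j(H^0(B)) \to K_j(B)$ is an isomorphism for $j \ge
0$, and both groups vanish for $j=-1$.
\end{enumerate}
\end{proposition}

The modules we shall assemble have no common bound on their
cohomological degrees, so we make them periodic. For the next two
lemmas, let $R$ be a von Neumann regular $k$-algebra, let $n \ge 2$
be even, and let $\Gamma = R[u,u^{-1}]$, with $u$ central of degree
$-n$ and with zero differential. Every graded $\Gamma$-module is
flat. We call a graded $\Gamma$-bimodule \emph{sparse} if it is
concentrated in degrees divisible by $n$; the two actions of $u$
need not agree. The localization step in the following proof is
modelled on \cite{BM}.

\begin{lemma}\label{devissage}
If $N$ is a sparse bimodule, then $\Kr_j(T_{\Gamma}(N)) = 0$ for $1
\le j \le n$.
\end{lemma}

\begin{proof}
Let $\Gamma_+ = R[u]$ and $N_+$ be the parts of degree $\le 0$. On
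either side $N_+$ is induced from the $R$-module $N^0$, and is
therefore flat. Put
$$\Sigma = \Gamma \ltimes N[-1], \qquad \Sigma_+ = \Gamma_+ \ltimes
N_+[-1], \qquad \Sigma_0 = R \ltimes N^0[-1].$$ The algebra
$T_{\Gamma_+}(N_+)$ lives in degrees $0,-n,-2n, \dots$, and its
degree zero part is $T_R(N^0)$. For $1 \le j \le n$, Lemma
\ref{koszul}(i) and Proposition \ref{quoted} give
$$\Kr_{j-1}( \Sigma_+ ) \simeq \Kr_j(T_{\Gamma_+}(N_+)) \simeq
\Kr_j(T_R(N^0)) \simeq \Kr_{j-1}( \Sigma_0 ) = 0.$$

The element $u$ is regular in $\Sigma_+$, and $u \Sigma_+ = \Sigma_+
u$. Inverting it gives $\Sigma$, and factoring it out gives
$\Sigma_0$. Hence there is a localization sequence
$$K( \Delta ) \to K( \Sigma_+ ) \to K( \Sigma ), \qquad \Delta =
\RHom_{\Sigma_+}( \Sigma_0, \Sigma_0 ).$$ The cohomology of $\Delta$
is $\Sigma_0 \oplus \Sigma_0[-n-1]$, which is zero in negative
degrees and equals $R$ in degree zero. By Proposition
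\ref{quoted}(ii), the group $K_{j-2}( \Delta )$ is the same as for
$N=0$. Splitting off the localization sequence for $N=0$, we find
that $\Kr_{j-1}( \Sigma_+ ) \to \Kr_{j-1}( \Sigma )$ is onto. Thus
$\Kr_{j-1}( \Sigma ) = 0$, and Lemma \ref{koszul}(i) completes the
proof.
\end{proof}

The next lemma is a converse of Lemma \ref{generic}. It says that a
composition of $m$ ghost maps between families over $\Gamma$ factors
through a Hochschild class of degree $m$ of the parameter ring.

\begin{lemma}\label{factoring}
Let $X_0 \xrightarrow{g_1} \cdots \xrightarrow{g_m} X_m = Y$ be
morphisms of dg $A$-$\Gamma$-bimodules, with $Y$ perfect over
$\Gamma$. Suppose $H^*(Z \otimes_A g_i) = 0$ for all $i$ and all $Z
\in \D(A)$. Then there are a sparse bimodule $N$ and a morphism
$\delta \colon N[-m] \to \Gamma$ in $\D ( \Gamma^e )$ such that $g_m
\cdots g_1$ factors through $Y \otimes_{\Gamma} \delta$ in the
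derived category of $A$-$\Gamma$-bimodules.
\end{lemma}

\begin{proof}
Put $N_0 = \Gamma$, and choose exact sequences
$$0 \to N_i \to I_i \to N_{i+1} \to 0$$
of graded bimodules with $I_i$ injective. As $\Gamma^e$ is
concentrated in degrees divisible by $n$, we may take all the terms
to be sparse. Let $N = N_m$, and let $\delta$ be the composition of
the connecting morphisms.

Put $Y^{\vee} = \RHom_{\Gamma}(Y, \Gamma )$ and $Z_i = Y^{\vee}
\otimes_A X_i$. Since $Y$ is perfect over $\Gamma$, morphisms $X_i
\to Y \otimes_{\Gamma} U$ correspond naturally to morphisms $Z_i \to
U$, for $U \in \D ( \Gamma^e )$. We must therefore factor the
composition
$$Z_0 \to Z_1 \to \cdots \to Z_m \to \Gamma$$
through $\delta$. The first $m$ arrows vanish in cohomology, and a
morphism into a shift of $I_i$ is determined by its effect on
cohomology. Hence any morphism $Z_{m-i} \to N_i[-i]$, when
restricted to $Z_{m-i-1}$, lifts to $N_{i+1}[-i-1]$. Applying this
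for $i = 0, \dots, m-1$ gives the factorization.
\end{proof}

To apply these lemmas, we turn morphisms into functors. Let $M$ be a
cofibrant $A$-bimodule and $T = T_A(M)$. Suppose given a $k$-linear
pair $(B,N)$, an $A$-$B$-bimodule $Y$ which is perfect over $B$, and
a morphism $\lambda \colon M \otimes_A Y \to Y \otimes_B N$ in the
derived category of $A$-$B$-bimodules. Consider the cone of
$$T \otimes_A M \otimes_A Y \otimes_B T_B(N) \to T \otimes_A Y \otimes_B
T_B(N),$$ where the map is the difference of multiplying $M$ into
$T$, and of applying $\lambda$ and multiplying $N$ into $T_B(N)$.
When $\lambda$ is represented by a map of bimodules, this cone is
the standard resolution of $Y \otimes_B T_B(N)$, on which $T$ acts
through $\lambda$. It is thus perfect over $T_B(N)$, and defines a
functor
$$\Phi_{\lambda} \colon \Perf T \to \Perf T_B(N).$$
The description as a cone shows that $\Phi_{\lambda}$ depends, up to
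isomorphism, only on the morphism $\lambda$ in the derived category,
and that its formation commutes with extension of scalars along maps
of pairs.

\begin{proposition}\label{upper}
If $m \ge 0$ is an integer with $m > \US A$, then $\dim ( \Perf A )
< m$.
\end{proposition}

\begin{proof}
The bimodule $M = A^![m]$ is contracting. Let $z \in \HH_d(A,A^!) =
\HH_{d+m}(A,M)$ be as in Lemma \ref{trace}, and put $j = d+m+1$. By
Theorem \ref{lifting}, there is a class $y \in K_j(T) \otimes \Q$
with $\dt (y) = \beta (z)$. Fix an even integer $n \ge j$.

Suppose that $\dim ( \Perf A ) \ge m$. Let $G$ run through a set of
representatives for the perfect left $A$-modules. By Lemmas
\ref{ghost} and \ref{trace}, for each $G$ there are morphisms of
perfect left modules
$$A^! \otimes_A F_m^G \to F_0^G \to F_1^G \to \cdots \to F_m^G$$
such that the last $m$ are $G$-ghosts, and such that the composition
$\varphi^G$ satisfies $\varphi^G_*(z) \neq 0$. We take the modules
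to be cofibrant, and represent the morphisms by maps of modules.

We now assemble these chains. Choose a finite dimensional vector
space $W_G$ whose dimension is at least that of each $H^*(F_i^G)$,
and let $R_G$ be the matrix algebra having $W_G$ as its simple right
module. For a set $J$ of indices, put
$$R_J = \prod_{G \in J} R_G, \qquad \Gamma_J = R_J[u,u^{-1}], \qquad
X_i^J = \prod_{G \in J} F_i^G \otimes_k W_G[u,u^{-1}],$$ where $u$
has degree $-n$ and the last product is taken degreewise. Each
cohomology group of $X_i^J$ is a direct summand of $R_J$. Hence
$H^*(X_i^J)$ is finitely generated projective over $\Gamma_J$, and
$X_i^J$ is perfect over $\Gamma_J$. The maps $\varphi^G$ give a map
$$\lambda_J \colon M \otimes_A X_m^J \to X_m^J \otimes_{\Gamma_J}
\Gamma_J[m].$$ Let $\zeta_J$ be the weight one component of the
image of $\beta (z)$ under $\Phi_{\lambda_J}$, an element of
$\HH_j(T_{\Gamma_J}( \Gamma_J[m]))$. These classes are compatible
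with shrinking $J$.

If $J = \{ G \}$, then $\Gamma_J$ is Morita equivalent to
$k[u,u^{-1}]$. Up to Morita equivalences, $\Phi_{\lambda_J}$ is then
induced by the map of pairs defined by $\varphi^G$, followed by
extension of scalars from $k$ to $k[u,u^{-1}]$. Hence $\zeta_J$ is
obtained by applying $\beta$ to the image of $\varphi^G_*(z)$ in
$\HH_d(k[u,u^{-1}])$. This image is nonzero by the K\"unneth
formula, and $\beta$ is injective. It follows that $\zeta_J \neq 0$
for every non-empty $J$.

For a perfect left module $H$, let $J(H)$ be the set of those $G$
having $H$ as a direct summand. These sets are non-empty and
directed under reverse inclusion. Denote by $R$, $\Gamma$, $X_i$,
$\lambda$ and $\zeta$ the colimits of the above objects over the
sets $J(H)$. Hochschild homology commutes with filtered colimits,
and so $\zeta \neq 0$. The ring $R$ is a quotient of a product of
matrix algebras, hence von Neumann regular, and $Y = X_m$ is perfect
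over $\Gamma = R[u,u^{-1}]$.

The induced maps $g_i \colon X_{i-1} \to X_i$ satisfy the hypothesis
of Lemma \ref{factoring}. Indeed, let $Z$ be a finitely generated
semifree $A$-module, and put $H = \Hom_A(Z,A)$. The functor $Z
\otimes_A - = \Hom_A(H,-)$ commutes with products and colimits, and
a $G$-ghost is an $H$-ghost whenever $G \in J(H)$. Hence $H^*(Z
\otimes_A g_i) = 0$. An arbitrary semifree module is a filtered
union of such modules $Z$.

By that lemma, $\lambda$ factors as
$$M \otimes_A Y \xrightarrow{\lambda'} Y \otimes_{\Gamma} N
\xrightarrow{1 \otimes \delta [m]} Y \otimes_{\Gamma} \Gamma [m]$$
with $N$ sparse. Replace $N$ by a cofibrant resolution, so that
$\delta [m]$ is a map of bimodules. As $N$ is flat on both sides,
this changes $T_{\Gamma}(N)$ only by a quasi-isomorphism. Now
$\Phi_{\lambda}$ is the composition
$$\Perf T \xrightarrow{\Phi_{\lambda'}} \Perf T_{\Gamma}(N) \to \Perf
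T_{\Gamma}( \Gamma [m]).$$ Since $1 \le j \le n$, Lemma
\ref{devissage} shows that $\Phi_{\lambda}(y)$ comes from $K_j(
\Gamma ) \otimes \Q$. Its Dennis trace therefore has weight zero.
But this trace is the image of $\beta (z)$, whose weight one
component is $\zeta \neq 0$, a contradiction.
\end{proof}

Together, the two propositions give our main theorem.

\begin{theorem}\label{main}
Let $A$ be a smooth and proper dg algebra over a field of
characteristic zero, with $\Perf A \neq 0$. Then
$$\LS A - 1 \le \dim ( \Perf A ) \le \US A.$$
\end{theorem}

\begin{proof}
Put $r = \dim ( \Perf A )$. This is a nonnegative integer, since the
proof of Lemma \ref{estimates} builds every perfect module from $A$
in a bounded number of steps. If $r+1 < \LS A$, then Proposition
\ref{lower} with $m = r+1$ gives $r \ge r+1$. If $r > \US A$, then
Proposition \ref{upper} with $m=r$ gives $r<r$.
\end{proof}

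\begin{corollary}\label{fractional}
Suppose that $S^q \simeq [p]$ on $\Perf A$, where $q \ge 1$. If $q$
does not divide $p$, then $\dim ( \Perf A ) = \lfloor p/q \rfloor$.
Otherwise $\dim ( \Perf A )$ equals $p/q$ or $p/q - 1$.
\end{corollary}

\begin{proof}
Both Serre dimensions are equal to $p/q$.
\end{proof}

\begin{remarks}
(i) The path algebra of a Dynkin quiver with Coxeter number $h$
satisfies $S^h \simeq [h-2]$ (cf.\ \cite{MY}). For a tensor product
of such algebras, the derived category therefore has dimension
$\lfloor \sum_i (1-2/h_i) \rfloor$ whenever the sum is not an
integer. Similarly, let $X \subseteq \mathbb{P}^{n+1}$ be a smooth
hypersurface of degree $3 \le d \le n+1$. The orthogonal complement
of $\mathcal{O}_X, \dots, \mathcal{O}_X(n+1-d)$ satisfies $S^d
\simeq [(n+2)(d-2)]$ (cf.\ \cite{Kuznetsov}). Its dimension is thus
$\lfloor (n+2)(d-2)/d \rfloor$ whenever $d$ does not divide $2n+4$.

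(ii) Both Serre dimensions of a smooth projective variety $X$ equal
$\dim X$. As pointed out in \cite{EL}, the upper bound in Theorem
\ref{main} therefore combines with Rouquier's lower bound to give
the equality $\dim ( \Perf X ) = \dim X$ predicted in \cite{Orlov},
here in characteristic zero.

(iii) Characteristic zero is used in Proposition \ref{goodwillie}
and Lemma \ref{trace}, and we do not know whether Theorem \ref{main}
holds in positive characteristic. Nor do we know whether the value
$p/q-1$ can occur in Corollary \ref{fractional}. The second
inequality of \cite[Conjecture 1.1]{EL}, which concerns the diagonal
dimension, is not treated here.
\end{remarks}

\end{document}
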